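# Sectorial normalization at the escape threshold and rigidity of integrable systems with a Kepler tail

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a particle attracted by a source with a periodic internal motion, the potential being Keplerian up to terms of order three at infinity. This class contains time-periodic potentials and the fields of rotating bodies. We prove that if such a system is integrable by real-analytic functions, even only near the escape threshold, then the potential does not depend on the internal phase. In particular, a uniformly rotating gravitational field is integrable only if it is axisymmetric. No smallness or genericity is assumed, and the integrals need not be algebraic. The proof carries over to this setting Bittmann's method of sectorial normalization for doubly-resonant saddle-nodes.

*Keywords:* integrability, rigidity, rotating potential, asymptotic paths, wide sectors.

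## 1. Introduction

We consider Hamiltonians of the form

$$H=\frac{|p|^2}{2}-\frac1{|q|}+E(I)+W(q,I,\theta,\sigma),\qquad W=O(|q|^{-3}),\tag{1.1}$$

where $q\in\mathbb R^d$, $d\in\{2,3\}$, and $\theta$ is an angle conjugate to $I$. They describe a particle and a source whose free motion is periodic, with phase $\theta$ and further variables $\sigma$. The choice $E(I)=I$, $\theta=t$ gives time-periodic potentials. When $\partial_\theta W=0$ the particle does not feel the phase, and we call the system **decoupled**.

Can a system which is not decoupled be integrable? The question has two origins.

1. A star in a rotating galaxy, or a satellite of a rotating body, conserves the Jacobi integral. Whether a non-axisymmetric rotating field can have a complete set of integrals is an old question of stellar dynamics [Va, CV]. Quadratic potentials give examples, but they do not come from a finite mass.
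2. One would like to find all the integrable members of an infinite-dimensional family of systems. The model problem is Birkhoff's conjecture on billiards. The main results on it assume polynomial integrals [Gl], closeness to an ellipse [KS], or a symmetry and a large foliated region [BM].

For rotating potentials, integrals quadratic in the momenta were investigated in [Va, CV, DGRW]. Differential Galois theory handles the Kepler potential plus a homogeneous rational term, under a condition on that term [PM]. See [SM] for non-homogeneous potentials, and [Ya, MPC] for the restricted three-body and the $n$-body problems. These Galois-theoretic results concern integrals which are meromorphic near a complex solution, and do not exclude real-analytic ones.

Real-analytic integrals are usually excluded by proving that the invariant manifolds of parabolic infinity cross transversally [Mo, GMS, GMPS]. This needs a small parameter or an exponentially small asymptotic formula, and is done one model at a time.

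Here we answer the question for the whole class (1.1), without computing any splitting.

### 1.1. Scope of the paper

Our starting point is Bittmann's paper [Bi], which builds on Teyssier's path method [Te]. To normalize a doubly-resonant saddle-node, Bittmann divides the vector field by a unit, so that its two opposite eigenvalues act as an exact rotation. He then integrates along asymptotic paths on which this rotation is neutral. The normalizing maps live on wide sectors, and the width makes them unique.

We do the same at infinity in (1.1). We take $\theta$ as time and keep it real while all other variables become complex. The limit elements of escaping orbits are then holomorphic in the Kepler energy $h$, on sectors of opening close to $2\pi$. (For hyperbolic $n$-body motions, which have no fast phase, analyticity of the limit data is proved in [DMMY].)

Two further steps turn this into a rigidity theorem.

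- For $h<0$, orbits go far out and come back. A first integral thereby becomes separately holomorphic in two different variables, and its dependence on the limit phase is exponentially small along one ray. The width of the sector forces this dependence to vanish.
- Integrability then implies that the energy exchanged in an encounter does not depend on the phase. We continue this identity analytically to fast encounters, where it can be tested explicitly. The use of fast particles is borrowed from inverse scattering [No].

We do not classify the integrable decoupled systems, and we do not allow a term of order $|q|^{-2}$ in $W$. In three dimensions we exclude integrability, not the existence of a single extra integral.

### 1.2. Definitions and main results

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$, let $\Lambda$ be an open interval, and let $\Sigma\subset\mathbb R^{2m}$ be an open ball ($m=0$ is allowed). The symplectic form is $dp\wedge dq+dI\wedge d\theta+\omega_\sigma$, with $\omega_\sigma$ standard. We write $h=|p|^2/2-1/|q|$.

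**Definition 1.1.** The Hamiltonian (1.1) has a **Kepler tail** if $E$ is real-analytic on $\Lambda$ with $E'>0$, and if for $|q|>R_0$
$$W=|q|^{-3}\,w\big(q/|q|,\,1/|q|,\,I,\theta,\sigma\big),$$
with $w$ real-analytic on $S^{d-1}\times(-1/R_0,1/R_0)\times\Lambda\times\mathbb T\times\Sigma$. For $R>R_0$ and $\eta>0$, the open set
$$Z(R,\eta)=\{|q|>R,\ |h|<\eta\}$$
is called a **threshold zone**.

**Definition 1.2.** The system is **integrable** on an open set $Z$ if it has real-analytic first integrals $F_1,\dots,F_N$ on $Z$ such that $\bigcap_i\ker dF_i$ is isotropic at each point of a dense subset of $Z$.

This covers Liouville integrability and its non-commutative version. No compactness of level sets is required.

**Theorem 1.3.** *If a Hamiltonian with a Kepler tail is integrable on some threshold zone, then $\partial_\theta W\equiv0$.*

In Section 3 we attach to an orbit escaping with positive speed its limit elements $(I,\sigma,h,\gamma,\tau)$. The pair $(h,\gamma)$ describes the limit hyperbola, and $\tau\in\mathbb T$ compares the internal phase with the time of pericentre passage. A first integral $F$ thus defines a function $F^+$ of the elements at $t=+\infty$ and a function $F^-$ of those at $t=-\infty$.

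**Theorem 1.4.** *Let $H$ have a Kepler tail and let $F$ be a real-analytic first integral on $Z(R,\eta)$. Then $F^+$ and $F^-$, which are defined for $0<h<\eta$, do not depend on $\tau$.*

**Remark 1.5.** Attraction is essential. In the repulsive potential $|q|^{-1}+(2+\cos t)|q|^{-3}$ every orbit escapes with positive speed. The components of the limit velocity are then commuting analytic first integrals.

### 1.3. Time-periodic potentials and rotating bodies

Call a potential $V$ **Keplerian at infinity** if $V=-M/|q|+W$, with $M>0$ constant and $W$ as in Definition 1.1. The exterior field of any bounded mass distribution with centre of mass at the origin has this property.

**Corollary 1.6.** *Let $V(q,t)$ be periodic in $t$ and Keplerian at infinity. Suppose that $|p|^2/2+V$ has $d$ real-analytic first integrals of the same period on a threshold zone, in involution and independent almost everywhere. Then $V$ is independent of $t$ near infinity.*

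*Proof.* Choose units with $M=1$ and period $2\pi$. Put $\theta=t$ and $E(I)=I$, add $H$ to the list of integrals, and apply Theorem 1.3. ∎

**Corollary 1.7.** *Let $V(q)$ be real-analytic on a connected open set and Keplerian at infinity, and let $\Omega\ne0$. If*
$$\tfrac12|p|^2-\Omega\,(q_1p_2-q_2p_1)+V(q)$$
*is Liouville integrable by real-analytic functions on a threshold zone, then $(q_1\partial_2-q_2\partial_1)V\equiv0$. For $d=2$, an additional real-analytic first integral exists if and only if $V$ has this rotational symmetry.*

*Proof.* In the inertial frame, the integrals become time-periodic integrals in involution for the rotating potential, so Corollary 1.6 applies. For the converse when $d=2$, use the angular momentum. ∎

The source may also react to the particle.

**Corollary 1.8.** *Consider a point mass and an axisymmetric rigid body in space, reduced by translations and by the rotation of the body about its axis. If this system is integrable, the exterior field of the body is that of a point mass.*

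*Proof.* The axis $\mathbf a$ of the free body precesses uniformly about its angular momentum $\mathbf M$. In local Andoyer variables and suitable units, the system has the form (1.1), with $I=|\mathbf M|$ and $\theta$ the precession angle.

By Theorem 1.3, the derivative of $W(q,\mathbf a)$ along $\mathbf M\times\mathbf a$ vanishes. For fixed $\mathbf a$, these vectors fill an open subset of the tangent plane to the sphere. So $W$ is independent of $\mathbf a$, hence radial. A radial harmonic function which is $O(|q|^{-3})$ is zero. ∎

### 1.4. Outline of the paper

Section 2 collects tools from complex analysis and describes Kepler motion in complex time. Section 3 constructs the asymptotic paths and the limit elements. Section 4 proves Theorem 1.4. Section 5 studies distant encounters and proves Theorem 1.3.

## 2. Background

### 2.1. Two lemmas of complex analysis

Both lemmas are classical. The first is due to Bernstein [Be], and the second is a form of Watson's uniqueness theorem.

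**Lemma 2.1.** *Let $D=\{|z|<2\}$. Let $f$ be bounded by $M$ on $([-1,1]\times D)\cup(D\times[-1,1])$, continuous on $[-1,1]^2$, and holomorphic in the variable which ranges over $D$. Then there is a holomorphic function on $\{|z_1|,|z_2|<1/3\}$ equal to $f$ at real points and bounded by $CM$, with $C$ absolute. Holomorphic dependence on parameters is preserved.*

*Proof.* The disc $D$ contains the ellipse with foci $\pm1$ whose semi-axes sum to $3$. Hence the double Chebyshev coefficients of $f$ satisfy
$$|c_{jk}|\le4M\min(3^{-j},3^{-k})\le 4M\,3^{-(j+k)/2}.$$
The $j$-th Chebyshev polynomial is bounded by $(3/2)^j$ on $|z|<1/3$. Since $3/2<\sqrt3$, the series converges there. ∎

**Lemma 2.2.** *Let $\pi/2<\alpha'<\alpha<\pi$, and let $f$ be bounded and holomorphic on $\{0<|h|<\eta,\ |\arg h|<\alpha\}$. If $|f(h)|\le C\exp(-c|h|^{-3/2})$ on the ray $\arg h=\alpha'$, then $f\equiv0$.*

*Proof.* Substitute $e^{i\alpha'}/h=2/\eta+z^{3/4}$, with $\operatorname{Im}z\ge0$. We obtain a bounded holomorphic function on the upper half-plane which is $O(\exp(-cz^{9/8}))$ on the positive axis. Its logarithmic integral diverges, so it is zero [Ko]. ∎

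### 2.2. Kepler motion in complex time

We use Jacobi's canonical elements $(T,h,\gamma)$ of a non-circular conic [Wh]. Here $T$ is the time since pericentre. When $h<0$, it is defined modulo $2\pi(-2h)^{-3/2}$.

The variable $\gamma\in\Gamma$ consists of the modulus $G>0$ of the angular momentum and of the orbital frame $(n,e)$. The vector $n$ points to the pericentre, and $e$ is the direction of the velocity there. For $d=3$, the chart $\Gamma$ omits the orbits in one reference plane. For $d=2$ there is one chart for each sense of rotation, and everything below applies to either. Each chart is connected, and
$$dp\wedge dq=dh\wedge dT+\omega_\gamma,$$
where $\omega_\gamma$ has constant coefficients.

Put $\varepsilon=\sqrt{1+2hG^2}$ and $r_p=G^2/(1+\varepsilon)$. With $\xi=\sqrt{2h}\,u$, the functions
$$A(u,h)=\frac{\sinh\xi-\xi}{(2h)^{3/2}},\qquad B(u,h)=\partial_uA=\frac{\cosh\xi-1}{2h}$$
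are entire, and the motion is parametrized by
$$T=r_pu+\varepsilon A,\qquad |q|=r_p+\varepsilon B,\qquad q=(r_p-B)\,n+G(u+2hA)\,e.\tag{2.1}$$

Let $x_0=(2\pi)^{2/3}/2>1.7$ and $\mathcal G=\mathbb C\setminus(-\infty,-x_0]$. For small $\delta>0$, set
$$\mathcal G_\delta=\{x:\operatorname{dist}(x,\mathbb C\setminus\mathcal G)>\delta(1+|x|)\}.$$
If $x\in\mathcal G_\delta$ and $|x'-x|\le\frac\delta4(1+|x|)$, then $x'\in\mathcal G_{\delta/2}$.

**Lemma 2.3.** *There is a holomorphic function $\varphi$ on $\mathcal G$, positive on the real points, with $A(\varphi(x),x)=1$. If $\psi(x)=B(\varphi(x),x)$, then on each $\mathcal G_\delta$*
$$|\varphi|\le C,\qquad|\psi|\ge c\,(1+|x|)^{1/2}.$$

*Proof.* For real $x>-x_0$, the equation has a unique positive solution, at which $B>0$. This defines $\varphi$ near the interval $(-x_0,\infty)$.

For $0<\arg x<\pi$, we must solve $k(\xi):=\sinh\xi-\xi=(2x)^{3/2}$. The right side ranges over the complement of the closed fourth quadrant $Q$. Let
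$$\Pi=\{\operatorname{Re}\xi>0,\ 0<\operatorname{Im}\xi<2\pi\}.$$
The map $k$ sends $\partial\Pi$ into $Q$, has no critical point in $\Pi$, and tends to infinity as $\operatorname{Re}\xi\to\infty$. Hence $k:\Pi\setminus k^{-1}(Q)\to\mathbb C\setminus Q$ is a covering of a simply connected domain.

The inverse branch with $\xi\sim 6^{1/3}\sqrt{2x}$ near $0$ extends $\varphi=\xi/\sqrt{2x}$ to the upper half-plane. Conjugation gives the lower one.

For $x\ne0$ we have $\xi\notin2\pi i\mathbb Z$, and $\psi(0)>0$, so $\psi$ has no zero. Since $|\operatorname{Im}\xi|\le2\pi$, we have $e^\xi\sim2(2x)^{3/2}$ as $x\to\infty$ in $\mathcal G_\delta$. Thus $\varphi\to0$ and $|\psi|\sim|2x|^{1/2}$, which gives the bounds. ∎

**Lemma 2.4.** *Fix real $h_0\ge0$ and $\gamma_0$, and fix $\delta>0$. For $T_0$ large and $r$ small, $q$ and $|q|$ extend to holomorphic functions $q$ and $\mathsf R$ on*
$$|T|>T_0,\quad|\arg T|<1,\quad|h-h_0|<r,\quad|\gamma-\gamma_0|<r,$$
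*where for $h_0=0$ we also require $hT^{2/3}\in\mathcal G_\delta$. On this set $|\mathsf R|\ge c|T|^{2/3}$, and $q/\mathsf R$ is as close as we wish to a fixed real unit vector. The same holds with $-T$ in place of $T$.*

*Proof.* If $h_0>0$, the first equation in (2.1) has a solution with $e^\xi\sim2(2h)^{3/2}T/\varepsilon$. Hence $\mathsf R\sim\sqrt{2h}\,T$ and $q/\mathsf R\to(-n+G\sqrt{2h}\,e)/\varepsilon$.

Let $h_0=0$. By homogeneity, $U(\tilde T)=\tilde T^{1/3}\varphi(h\tilde T^{2/3})$ solves $A(U,h)=\tilde T$. With $u=U(\tilde T)$, Kepler's equation becomes
$$\tilde T-T=(1-\varepsilon)\tilde T-r_pU(\tilde T).$$
Take $\kappa$ small compared with $\delta$. On the disc $|\tilde T-T|\le\kappa|T|$, the right side is $O(r|T|+|T|^{1/3})$. By Rouché's theorem there is a unique solution in this disc. It is holomorphic, and real for real data.

Lemma 2.3 gives $|B|\ge c(|T|^{2/3}+|h|^{1/2}|T|)$ and $|u+2hA|\le C(|T|^{1/3}+|h||T|)$. By (2.1), $|\mathsf R|\ge c|T|^{2/3}$ and
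$$q/\mathsf R=-n+O(|T|^{-1/3}+|h|^{1/2}).$$
Negative times follow because $q\cdot n$ is even and $q\cdot e$ is odd in $T$. ∎

## 3. Asymptotic paths and limit elements

### 3.1. Isochronous preparation

Fix a value $\mathcal E$ of $H$, and put
$$I_0(h)=E^{-1}(\mathcal E-h),\qquad\nu(h)=-I_0'(h)=1/E'(I_0(h)).$$
For $|q|$ large we have $\dot\theta>0$, and the equation $H=\mathcal E$ has the solution $I=I_0(h)-K$, with $K=O(|q|^{-3})$. With $\theta$ as time, the motion has Hamiltonian $-I$ [Wh]. Set
$$s=T/\nu(h),\qquad\tau=s-\theta,\qquad y=(\sigma,\gamma),\qquad\zeta=(\tau,h,y).$$
Since $dh\wedge dT=\nu\,dh\wedge ds$, the equations are
$$\frac{d\tau}{d\theta}=\frac{\partial_hK}{\nu},\qquad\frac{dh}{d\theta}=-\frac{\partial_sK}{\nu},\qquad\frac{dy}{d\theta}=\mathbb J\nabla_yK.\tag{3.1}$$
Here $K=K(\theta,s,h,y)$ is $2\pi$-periodic in $\theta$ and is evaluated at $s=\theta+\tau$, and $\mathbb J$ is a constant matrix. The flow preserves
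$$\omega_{\mathcal E}=\nu(h)\,dh\wedge d\tau+\omega_\sigma+\omega_\gamma,$$
which is the restriction of the symplectic form to the sections $\{\theta=\text{const},\,H=\mathcal E\}$.

In physical time, a complex value of $I$ would in general make $\operatorname{Im}\theta$ grow linearly. In (3.1) the phase stays real whatever $\zeta$ is.

Fix a real point $(h_0,y_0)$ with $h_0\ge0$ and $\mathcal E-h_0\in E(\Lambda)$. The scaling
$$(q,p,I,\sigma,t)\mapsto(c^2q,\,c^{-1}p,\,cI,\,c^{1/2}\sigma,\,c^3t)$$
preserves our class of systems. When $h_0=0$, we use it to arrange $\nu(0)=1$.

**Lemma 3.1.** *Given $\delta>0$, there are $s_0$ and $r$ such that, for real $\theta$, the function $K$ is holomorphic on*
$$|s|>s_0,\quad|\arg s|<\tfrac12,\quad|h-h_0|<2r,\quad|y-y_0|<2r,$$
*with $hs^{2/3}\in\mathcal G_{\delta/2}$ if $h_0=0$. On this set*
$$|\partial_hK|\le C|s|^{-4/3},\qquad|\partial_sK|\le C|s|^{-3},\qquad|\nabla_yK|\le C|s|^{-2}.\tag{3.2}$$

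*Proof.* Apply Lemma 2.4 and the implicit function theorem on a larger domain of the same shape, with $\delta/8$ in place of $\delta/2$. There $K$ is holomorphic and $|K|\le C|s|^{-2}$. Cauchy's inequalities on discs of radii $c|s|^{-2/3}$ in $h$, $c|s|$ in $s$ and $c$ in $y$ give (3.2). ∎

### 3.2. Asymptotic paths

Let $a<a'\le\infty$. We say that a complex point $\zeta=(\tau,h,y)$ is **admissible on** $[a,a']$ if
$$|\tau|<a/4,\qquad|h-h_0|<r,\qquad|y-y_0|<r,$$
and if, when $h_0=0$, we have $h(\theta+\tau)^{2/3}\in\mathcal G_\delta$ for all finite $\theta\in[a,a']$.

**Proposition 3.2.** *There are $\theta_0\in2\pi\mathbb N$ and $C$ with the following property. If $a\ge\theta_0$ and $\zeta$ is admissible on $[a,a']$, then (3.1) has a unique solution $\zeta(\theta)$ on this interval such that $\zeta(a')=\zeta$ and*
$$|\tau(\theta)-\tau|\le C\theta^{-1/3},\qquad|h(\theta)-h|\le C\theta^{-2},\qquad|y(\theta)-y|\le C\theta^{-1}.\tag{3.3}$$
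*It is holomorphic in $\zeta$ on the interior of the admissible set, and real when $\zeta$ is real. The same holds for $\theta\le-\theta_0$.*

*Proof.* Write (3.1) as $d\zeta/d\theta=X(\theta,\zeta)$. Consider continuous maps $\chi=(\chi_\tau,\chi_h,\chi_y)$ on $[a,a']$, with the norm
$$\|\chi\|=\sup_\theta\max\big(|\chi_\tau|,\ \theta^{2/3}|\chi_h|,\ |\chi_y|\big).$$
There is $c>0$, depending on $\delta$ and $r$, such that $\zeta+\chi(\theta)$ stays in the domain of Lemma 3.1 whenever $\|\chi\|<c$ and $\theta_0$ is large. By (3.2), the three components of
$$(\mathcal T\chi)(\theta)=-\int_\theta^{a'}X(\vartheta,\zeta+\chi(\vartheta))\,d\vartheta$$
obey the bounds (3.3).

So $\mathcal T$ maps the ball of radius $c$ holomorphically into the ball of radius $C\theta_0^{-1/3}$. By Cauchy's inequality, it contracts the closed ball of radius $c/2$ when $\theta_0$ is large. Its fixed point gives the solution. Holomorphy and reality pass to the limit of the iterates. ∎

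For $h_0=0$, $a'=\infty$ and real $\tau$, the map $\zeta\mapsto\zeta(\theta_0)$ is our **sectorial normalizing map**. By taking $\delta$ small, we define it on sectors $|\arg h|<\alpha$ with $\alpha$ arbitrarily close to $\pi$.

### 3.3. Limit elements

Let
$$\mathcal D=\{(I,\sigma,h,\gamma,\tau)\in\Lambda\times\Sigma\times(0,\infty)\times\Gamma\times\mathbb T\}.$$
We equip each level $\mathcal D_{\mathcal E}=\{E(I)+h=\mathcal E\}$ with the form $\omega_{\mathcal E}$. Up to sign, $\partial_\tau$ is the Hamiltonian vector field of $I$ on $\mathcal D_{\mathcal E}$. An orbit has **outgoing elements** $D\in\mathcal D$ if $(I,\sigma,h,\gamma,\tau)\to D$ as $\theta\to+\infty$. **Incoming elements** are defined in the same way at $-\infty$.

**Proposition 3.3.**

1. *Each $D\in\mathcal D$ is the set of outgoing elements of exactly one orbit.*
2. *Locally in $D$ and for $a$ large, the point of this orbit on the section $\theta=a$ depends on $D$ through a real-analytic local diffeomorphism, which is symplectic on each energy level.*
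3. *Suppose that $|q|\to\infty$ along a forward orbit while $(I,\sigma,h,\gamma)$ stays in a compact subset of $\Lambda\times\Sigma\times(0,\infty)\times\Gamma$. Then this orbit has outgoing elements.*

*The same statements hold for incoming elements.*

*Proof.* Apply Proposition 3.2 with $h_0>0$ and $a'=\infty$. In this case $\mathcal E$ can be carried along as a further complex parameter. This gives existence and analyticity. By (3.2), any orbit with limit $D$ eventually satisfies (3.3), which gives uniqueness.

The pull-back of $\omega_{\mathcal E}$ by $\zeta\mapsto\zeta(\theta)$ is independent of $\theta$. This map tends to the identity uniformly on a complex neighbourhood, so the pull-back equals $\omega_{\mathcal E}$. This proves (2).

In (3), the bounds (3.2) hold uniformly by compactness. Hence $ds/d\theta\to1$, the right side of (3.1) is integrable, and $\zeta(\theta)$ converges. ∎

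If $F$ is a real-analytic first integral on $Z(R,\eta)$, let $F^\pm(D)$ be its value on the far part of the orbit with outgoing or incoming elements $D$. The functions $F^\pm$ are real-analytic on the connected set $\mathcal D\cap\{h<\eta\}$.

## 4. First integrals in wide sectors: proof of Theorem 1.4

Fix $\mathcal E\in E(\Lambda)$, take $h_0=0$, and fix a real $y_0$. Put
$$c_0=1/60,\qquad\beta=c_0/50.$$
Choose $\delta$ so that $\mathcal G_\delta$ contains the disc $|x|\le1.6$ and the sector $|\arg x|\le\pi-\beta/2$. We enlarge $\theta_0>48$ and shrink $r$ so that all the real solutions given by Proposition 3.2 lie in $Z(R,\eta)$.

### 4.1. Continuation along the paths

We have no control on the size of the complex domain of $F$. The next lemma shows that none is needed.

**Lemma 4.1.** *There are $\theta_1$ and $\eta_1>0$ with the following property. Let $\theta_1\le a'\le\infty$, and let $\zeta$ be admissible on $[\theta_0,a']$, with*
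$$|\operatorname{Re}\tau|<10,\qquad|\operatorname{Im}\tau|,\ |h|,\ |y-y_0|<\eta_1.$$
*Then $\zeta(\theta_0)$ lies in a fixed domain on which $F|_{\theta=\theta_0}$ is holomorphic and bounded. The same holds for negative times.*

*Proof.* For any $\theta_1>\theta_0$, consider the map $\Phi:\zeta\mapsto\zeta(\theta_0)$ of Proposition 3.2 with terminal time $\theta_1$. It is defined on
$$|\tau|<12,\qquad|\theta_1^{2/3}h|<\tfrac12,\qquad|y-y_0|<r,$$
provided $\theta_1$ is large, and it is bounded independently of $\theta_1$. By Cauchy's inequalities it is Lipschitz in $(\tau,\theta_1^{2/3}h,y)$ on a smaller polydisc, uniformly in $\theta_1$.

By (3.3), the real points $\Phi(\tau',0,y_0)$ with $|\tau'|\le10$ lie in a compact subset $\mathcal K$ of the zone which is independent of $\theta_1$. The function $F|_{\theta=\theta_0}$ is holomorphic and bounded on a complex neighbourhood of $\mathcal K$.

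Now let $\zeta$ be as in the statement. By (3.3), in the rescaled variables, $\zeta(\theta_1)$ is within $C(\eta_1\theta_1^{2/3}+\theta_1^{-1/3})$ of $(\operatorname{Re}\tau,0,y_0)$. So $\zeta(\theta_0)=\Phi(\zeta(\theta_1))$ is within a constant times this distance of $\mathcal K$. Choose first $\theta_1$ large, then $\eta_1$ small. ∎

### 4.2. Continuation near apocentre

Let $\rho$ be a large parameter. We work on the section $\theta\in2\pi\mathbb Z$, with coordinates $(s,h,y)$. For $h<0$, the points $(s,h,y)$ and $(s-P(h),h,y)$ coincide, where
$$P(h)=2\pi(-2h)^{-3/2}/\nu(h).$$
Introduce
$$z_+=\frac s\rho-\pi,\qquad z_-=\frac{s-P(h)}{\rho}+\pi.$$
They measure the time since the last pericentre and the time to the next one. For $|z_\pm|<1/10$, we recover $s=\rho(\pi+z_+)$, and we recover $h$ holomorphically from $P(h)=\rho(2\pi+z_+-z_-)$. For $\rho$ large, $|\rho^{2/3}h+\frac12|<0.05$.

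**Lemma 4.2.** *For $\rho$ large, the restriction of $F$ to the section extends to a holomorphic function $\tilde F$ on*
$$|z_\pm|<c_0,\qquad|y-y_0|<\eta_1,$$
*which is bounded independently of $\rho$.*

*Proof.* Consider the points with
$$|\operatorname{Re}s-\pi\rho|<\rho,\quad|\operatorname{Im}s|<\eta_1,\quad|h|<0.6\,\rho^{-2/3},\quad|y-y_0|<\eta_1.\tag{4.1}$$
Choose $a'\in2\pi\mathbb N$ with $|\operatorname{Re}s-a'|<10$. Since $0.6(\pi+1)^{2/3}<1.6$, the point $\zeta=(s-a',h,y)$ is admissible on $[\theta_0,a']$. By Lemma 4.1 we may set
$$F_{\rm out}(s,h,y)=F(\theta_0,\zeta(\theta_0)).$$
At real points this equals $F$, because $F$ is a first integral. By the identity theorem it is independent of the choice of $a'$. Thus $F_{\rm out}$ is holomorphic and uniformly bounded on (4.1).

Following orbits forward to $\theta=-\theta_0$, we obtain in the same way an extension $F_{\rm in}$. Its domain is (4.1) with $-\pi\rho$ in place of $\pi\rho$.

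The function $F_{\rm out}(s,h,y)$ is defined for real $z_+$ and complex $z_-$. The function $F_{\rm in}(s-P(h),h,y)$ is defined for real $z_-$ and complex $z_+$. When $z_+$, $z_-$ and $y$ are all real, both equal $F$ at the same point. They therefore agree for real $z_\pm$ and complex $y$. Apply Lemma 2.1 in the variables $20z_\pm$, with $y$ as a parameter. ∎

By the identity theorem again, $\tilde F=F_{\rm out}$ on the convex part of the domain where $|\operatorname{Im}s|<\eta_1$.

### 4.3. Proof of Theorem 1.4

Fix a real $y$ with $|y-y_0|<\eta_1/2$, and let
$$\mathcal S=\{0<|h|<\eta_1,\ |\arg h|<\pi-\beta/2\}.$$
For $h\in\mathcal S$ and real $|\tau|<10$, the point $\zeta=(\tau,h,y)$ is admissible on $[\theta_0,\infty]$. Put
$$f(\tau,h)=F(\theta_0,\zeta(\theta_0)),\qquad f_k(h)=\int_{-\pi}^{\pi}f(\tau,h)e^{-ik\tau}\,d\tau.$$
By Lemma 4.1, these functions are bounded and holomorphic in $h\in\mathcal S$. For $h>0$ we have $f=F^+$. Hence $f$ is $2\pi$-periodic in $\tau$ for $h>0$, and so for all $h\in\mathcal S$.

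Now take $h=\frac12\rho^{-2/3}e^{i(\pi-\beta)}$, with $\rho$ large. Then
$$|P(h)/\rho-2\pi|\le3\pi\beta+o(1)<c_0/4.$$
Let $a\in2\pi\mathbb N$ be closest to $\pi\rho$. For all complex $\tau$ with $|\tau|<\beta\rho/4$, the point $\zeta=(\tau,h,y)$ is admissible on $[a,\infty]$, because $|\arg(\theta+\tau)|<\beta/4$ there. By (3.3), the point of its path on the section $\theta=a$ has coordinates
$$s=a+\tau+O(\rho^{-1/3}),\qquad h+O(\rho^{-2}),\qquad y+O(\rho^{-1}).$$
It therefore lies in the domain of $\tilde F$. Let $g(\tau)$ be the value of $\tilde F$ at this point. The function $g$ is holomorphic on $|\tau|<\beta\rho/4$ and bounded independently of $\rho$.

For real $|\tau|<9$, the same point satisfies $|\operatorname{Im}s|<\eta_1$, so $\tilde F=F_{\rm out}$ there. The path used to define $F_{\rm out}$ is the continuation of the one we are following. Hence $g(\tau)=f(\tau,h)$ for these $\tau$, and $g$ is $2\pi$-periodic. Moving the contour to $\operatorname{Im}\tau=\pm\beta\rho/8$ gives, for $k\ne0$,
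$$|f_k(h)|\le Ce^{-\beta\rho/8},\qquad\rho=(2|h|)^{-3/2}.$$
By Lemma 2.2, $f_k\equiv0$ on $\mathcal S$.

Thus $\partial_\tau F^+=0$ on a non-empty open subset of $\mathcal D_{\mathcal E}\cap\{h<\eta\}$. This set is connected, so the identity holds on all of it. The levels with $\mathcal E\in E(\Lambda)$ fill an open subset of $\mathcal D\cap\{h<\eta\}$, so the identity holds everywhere. Exchanging positive and negative times gives the result for $F^-$. ∎

## 5. Distant encounters and rigidity

### 5.1. The scattering map

For $D\in\mathcal D$, let $v=\sqrt{2h}$ be the speed at infinity and $b=G/v$ the impact parameter. Let $\mathcal C$ be a connected, relatively compact open set of values of $(I,\sigma,n,e)$, with the frame in our chart. Put
$$\mathcal U=\{D\in\mathcal D:\ (I,\sigma,n,e)\in\mathcal C,\ b>b_0,\ v^2b>b_0\}.$$
This set is connected and invariant under translations of $\tau$.

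**Lemma 5.1.** *If $b_0$ is large, the orbit with incoming elements $D\in\mathcal U$ exists for all time and has outgoing elements $S(D)$. The function $|q|$ has a unique minimum, at a time $t_*$ which is a non-degenerate critical point. Along the orbit, $v^2/4\le h\le3v^2/4$ and*
$$|q(t)|^2\ge c\big(b^2+v^2(t-t_*)^2\big).\tag{5.1}$$
*The variations of $I$, $\sigma$ and $q\wedge p$ are $O(v^{-1}b^{-2})$, and that of $h$ is $O(b^{-3})$. The map $S$ is real-analytic, and symplectic on each energy level.*

*Proof.* Fix a small $\kappa>0$. Consider the maximal interval $(-\infty,t_1)$ on which $|h-v^2/2|<v^2/4$, the pair $(I,\sigma)$ is within $\kappa$ of its incoming value, and $q\wedge p$ is within $\kappa bv$ of its incoming value.

On this interval $|q|\ge r_p\ge cb$ and $|p|\le Cv$. Moreover
$$\frac{d^2}{dt^2}\frac{|q|^2}2=2h+\frac1{|q|}+O(|q|^{-3})\ge\frac{v^2}2.$$
This gives (5.1), where $t_*\le t_1$ is the point of minimum on the closed interval. Hence $\int|q|^{-j}dt\le Cv^{-1}b^{1-j}$ for $j\ge2$.

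The derivatives of $I$, $\sigma$ and $q\wedge p$ are $O(|q|^{-3})$, and $\dot h=O(v|q|^{-4})$. This gives the stated variations. Since $vb^2>b_0^2$ and $v^2b^3>b_0^3$, they are much smaller than the margins allowed. So $t_1=+\infty$.

Proposition 3.3(3) provides the outgoing elements. The map $S$ is obtained from the local diffeomorphisms of Proposition 3.3(2) and the transition map between two sections. It is therefore analytic, and symplectic on each level. ∎

The change of internal action during the encounter,
$$\Delta=I\circ S-I=-\int_{\mathbb R}\partial_\theta W\,dt,$$
is thus a real-analytic function on $\mathcal U$.

### 5.2. Fast encounters

Suppose that $\partial_\theta W\not\equiv0$. By Definition 1.1,
$$\partial_\theta W=W_j+O(|q|^{-j-1})$$
for some $j\ge3$, where $W_j\not\equiv0$ is homogeneous of degree $-j$ in $q$.

**Lemma 5.2.** *Suppose that $\partial_\tau\Delta=0$ on $\mathcal U$. Then, for $(I,\sigma,n,e)\in\mathcal C$ and $\lambda>0$, the function*
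$$\Psi(\theta)=\int_{\mathbb R}W_j\big(\lambda n+te,\ I,\ \theta+E'(I)t,\ \sigma\big)\,dt$$
*is constant.*

*Proof.* Take incoming elements with these $(I,\sigma,n,e)$, with $b=\lambda v$, and with arbitrary $\tau$. Let $v\to\infty$. We shift time so that $t_*=0$, and write $\theta_*=\theta(0)$. All the estimates below are uniform in $\tau$.

The Runge–Lenz vector has length $\varepsilon\sim\lambda v^3$ and derivative $O(v|q|^{-3})$. Its direction therefore changes by $o(1)$ along the orbit. At $t=0$ it points along $q(0)$, and $q(0)\perp p(0)$. Together with Lemma 5.1, this gives
$$q(0)/v\to\lambda n,\qquad p(0)/v\to e.$$
Since $\ddot q=O(v^{-2})$, we obtain, locally uniformly in $t$,
$$q(t)/v\to\lambda n+te,\qquad\theta(t)-\theta_*\to E'(I)t.$$
By (5.1), $v^j|\partial_\theta W|\le C(\lambda^2+t^2)^{-j/2}$ along the orbit. Hence
$$v^j\Delta=-\Psi(\theta_*)+o(1).\tag{5.2}$$

Lift $\theta$ and $\tau$ to $\mathbb R$. For fixed $v$, the phase $\theta_*$ is continuous in $\tau$. Increasing $\tau$ by $2\pi$ gives the same orbit with $\theta$ decreased by $2\pi$. So $\theta_*$ takes all values as $\tau$ varies. The left side of (5.2) does not depend on $\tau$, and therefore $\Psi$ is constant. ∎

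### 5.3. Proof of Theorem 1.3

Let $F_1,\dots,F_N$ be integrals on $Z(R,\eta)$ as in Definition 1.2. Fix $\mathcal C$ and $\mathcal U$ as above.

Let $\mathcal U'\subset\mathcal U$ be the non-empty open set where $v^2<\eta$ and $cb^2>R^2$, with $c$ as in (5.1). By Lemma 5.1, the corresponding orbits stay in the zone. Hence $F_i^-=F_i^+\circ S$ on $\mathcal U'$.

By Theorem 1.4, the two vector fields $\partial_\tau$ and $S^*\partial_\tau$ annihilate every $F_i^-$. They are tangent to the energy levels. Transport them to a far section by Proposition 3.3(2), where they lie in $\bigcap_i\ker dF_i$. The set of points where this space is isotropic is dense and invariant under the flow, so it is dense in the section. By continuity,
$$\omega_{\mathcal E}(\partial_\tau,S^*\partial_\tau)=0\quad\text{on }\mathcal U'.$$
Since $S$ is symplectic, $S^*\partial_\tau$ is, up to sign, the Hamiltonian vector field of $I\circ S$. The identity therefore says that $\partial_\tau\Delta=0$ on $\mathcal U'$. As $\Delta$ is analytic and $\mathcal U$ is connected, $\partial_\tau\Delta=0$ on all of $\mathcal U$.

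Suppose that $\partial_\theta W\not\equiv0$, and write
$$W_j=\sum_{k\ne0}W_{j,k}(q,I,\sigma)\,e^{ik\theta}.$$
There is no term $k=0$, because $W_j$ is a derivative with respect to $\theta$.

Since $\mathcal C$ was arbitrary, Lemma 5.2 holds for all $(I,\sigma)$ and all frames in the charts. By continuity it holds for all orthonormal pairs $(n,e)$. Take the $k$-th Fourier coefficient of $\Psi$, substitute $t=\lambda u$, and use homogeneity. We obtain
$$\int_{\mathbb R}W_{j,k}(n+ue,I,\sigma)\,e^{ikE'(I)\lambda u}\,du=0\qquad\text{for all }\lambda>0.$$
Replacing $e$ by $-e$ gives the same identity for $\lambda<0$.

The continuous integrable function $u\mapsto W_{j,k}(n+ue,I,\sigma)$ thus has zero Fourier transform, and so it vanishes. At $u=0$ this gives $W_{j,k}(n,I,\sigma)=0$ for every unit vector $n$. Hence $W_j\equiv0$, a contradiction. ∎
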